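\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{indentfirst}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Proposition}[theoremalph]{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\Diff}{{\rm Diff}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\inte}{{\rm int}\,}

\begin{document}

\title{Generic diffeomorphisms cannot be classified}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in dimension at least three, for every $1\le r\le\infty$,
no residual set of $C^r$ diffeomorphisms admits a Borel classification
up to topological conjugacy by numerical invariants or by countable
structures.
\end{abstract}

\section{Introduction}

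Throughout, $M$ is a closed Riemannian manifold of dimension $d\ge3$,
and $r\in\{1,2,\dots,\infty\}$. With the $C^r$ topology, the set
$\Diff^r(M)$ of $C^r$ diffeomorphisms is a Polish space. We write
$f\simeq g$ if $f$ and $g$ are \emph{topologically conjugate}, that is,
$H\circ f=g\circ H$ for some homeomorphism $H$ of $M$. A set is
\emph{residual} if its complement is meagre.

A \emph{countable structure} is a structure on $\mathbb N$ in a
countable language, such as a graph, a group or a sequence of integers.
The structures in a given language form a Polish space. A set
$\cR\subset\Diff^r(M)$ is \emph{classifiable} if there is a Borel map
$I$ from $\cR$ to such a space for which
$$f\simeq g\quad\Longleftrightarrow\quad
I(f)\text{ is isomorphic to }I(g).$$
A complete Borel invariant with values in a Polish space, for example a
sequence of real numbers, is a special case. Indeed, a point is coded by
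the list of basic open sets that contain it.

Smale \cite{Sma67} proposed to look for a residual set of
diffeomorphisms that can be described by numerical and algebraic
invariants. The following is known.
\begin{itemize}
\item Structurally stable diffeomorphisms fall into countably many
conjugacy classes, but in general they are not dense \cite{Sma66}. This
does not exclude a classification with uncountably many classes.
\item For the space of \emph{all} smooth diffeomorphisms, Foreman and
Gorodetski \cite{FG22} showed that there is no complete Borel numerical
invariant in dimension at least two, and that conjugacy is not a Borel
relation in dimension at least five. Peng \cite{Pen25} excluded
countable structures in dimension at least two.
\end{itemize}
The theorems in the second item say nothing about what remains after a
meagre set is discarded, as Smale's problem allows. To our knowledge
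that question has been open.

Most of the paper is devoted to the following statement.

\begin{Proposition}\label{Prop:family}
There is a nonempty open set $\cU\subset\Diff^r(M)$ with the following
property. For every residual set $\cR\subset\Diff^r(M)$, there is a
Borel map $t\mapsto f_t$ from $[-1,1]^{\mathbb N}$ to $\cR\cap\cU$ such
that
$$f_t\simeq f_{t'}\quad\Longleftrightarrow\quad
\lim_{k\to\infty}(t_k-t'_k)=0.$$
\end{Proposition}

The idea comes from Yang and Gan \cite{YG09}. They use weak eigenvalues
to obtain short normally hyperbolic periodic curves, and a Baire
argument to pass these curves from perturbations to the generic
diffeomorphism. We produce normally attracting periodic curves of
\emph{definite} length. A sink can be moved along such a curve by an
arbitrarily small perturbation that preserves the conjugacy class, and
we run the Baire argument for all its positions at once. Moving
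infinitely many sinks then changes the conjugacy class, unless the
displacements tend to zero.

Several other ideas are borrowed. Cycles with non-real eigenvalues were
used to create sinks by Bonatti and D\'{\i}az \cite{BD99}. Raising the
order of a tangency step by step is due to Gonchenko, Shilnikov and
Turaev (see \cite{GST07}). Kaloshin \cite{Kal00} used degenerate
tangencies to make curves of periodic points. Spreading a deformation
over many fundamental domains appears in \cite{BCVW08}. The last
construction is a Cantor scheme of the usual Glimm--Effros kind.

Hjorth \cite[Chapter 3]{Hjo00} proved that the translation action of
$c_0$ on $\mathbb R^{\mathbb N}$ is turbulent, with the following
consequence. If a Borel map from $\mathbb R^{\mathbb N}$ to countable
structures takes isomorphic values at $x$ and $x'$ whenever
$x_k-x'_k\to0$, then it sends a residual set into one isomorphism class.
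If $I$ classified a residual set $\cR$, this would apply to
$x\mapsto I(f_{(\sin x_k)_k})$. By Proposition \ref{Prop:family}, the
preimage of an isomorphism class is empty or of the form
$\{x:\sin x_k-\sin x_k'\to0\}$, which is meagre. This contradiction
proves

\begin{theoremalph}
If $\dim M\ge3$ and $1\le r\le\infty$, then no residual subset of
$\Diff^r(M)$ is classifiable. In particular, no residual subset has a
complete Borel numerical invariant of topological conjugacy.
\end{theoremalph}

On the circle the conclusion fails, since Morse--Smale diffeomorphisms
are open and dense. Our method does not cover surfaces.

\section{Proof of Proposition \ref{Prop:family}}

We first choose $\cU$. We then show that homoclinic tangencies along
long arcs, long periodic curves and movable sinks occur densely in
$\cU$. Below, \emph{smooth} means $C^\infty$, and a \emph{saddle} is a
hyperbolic periodic orbit that is not a sink.

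We use two hyperbolic fixed points $P$ and $Q$ of the following type.
\begin{itemize}
\item $P$ has exactly two expanding eigenvalues, $\alpha=|\alpha|e^{i\theta}$
and $\bar\alpha$, and they are not real.
\item $Q$ has exactly one expanding eigenvalue $\lambda<-1$. It has a
simple eigenvalue $\mu\in(0,1)$ with $|\lambda|\mu<1$, and its remaining
eigenvalues have modulus less than $\mu$.
\end{itemize}
Transverse intersections of $W^u(P)$ and $W^s(Q)$ are then curves. Let
$\gamma$ be a compact arc in such a curve. We call $g$ \emph{prepared}
for $\gamma$ if it is smooth and satisfies three conditions.
\begin{itemize}
\item In smooth charts on small closed neighborhoods $N_P$ and $N_Q$ of
$P$ and $Q$, which are products of balls, $g$ has the forms
$$(z,y)\mapsto(\alpha z,Ay),\qquad (u,c,s)\mapsto(\lambda u,\mu c,Bs).$$
Here $z\in\mathbb C$, $u,c\in\mathbb R$, $y,s\in\mathbb R^{d-2}$,
$\|A\|<1$ and $\|B\|<\mu$.
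\item For each $k\ge1$, the numbers $1$, $\theta/2\pi$ and
$\log|\alpha|/\log(|\lambda|\mu^{-k-1})$ are rationally independent.
\item Some backward iterate $\gamma^-$ of $\gamma$ lies in
$\{y=0\}\cap\inte N_P$, and some direction in $\mathbb C$ is nowhere
tangent to $\gamma^-$.
\end{itemize}

\begin{Lemma}\label{Lem:open}
There are a nonempty open set $\cU\subset\Diff^r(M)$, finitely many
disjoint closed balls, and constants $i_0,L\ge1$, such that the
following hold for $g\in\cU$.
\begin{enumerate}
\item Every fixed point $O$ is hyperbolic and lies in the interior of
one of the balls, denoted $V_O$. It is the only full orbit in $V_O$.
\item There are fixed points $P,Q$ as above, and transitive hyperbolic
sets $\Lambda_P\ni P$ and $\Lambda_Q\ni Q$ with
$W^u(\Lambda_Q)\cap W^s(\Lambda_P)\ne\emptyset$.
\item There is an arc $\gamma_g:[-6,6]\to W^u(P)\pitchfork W^s(Q)$ that
depends continuously on $g$ and is disjoint from its iterates and from
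the balls. Moreover, $g^i(\gamma_g)\subset\inte V_Q$ for $i\ge i_0$, and
$g^i\circ\gamma_g$ is $L$-Lipschitz for every $i\in\mathbb Z$.
\end{enumerate}
The maps $g$ that are prepared for $\gamma_g$ are dense in $\cU$.
\end{Lemma}

\begin{proof}
Inside a chart, prescribe orientation preserving linear maps on two
small balls, with fixed points $P,Q$ of the above type. Prescribe the
map on three more balls so as to obtain a transverse intersection of
$W^u(P)$ with $W^s(Q)$, a point of $W^u(Q)\cap W^s(P)$, and a transverse
homoclinic point of $Q$. These embeddings of disjoint balls can be
chosen orientation preserving and with disjoint images, so they extend
to a diffeomorphism of $M$.

We use the stabilization theorem of \cite{BDK12}. It concerns a
diffeomorphism with a heterodimensional cycle between two saddles whose
indices differ by one, one of which has a nontrivial homoclinic class.
It states that arbitrarily $C^1$ close there is a $C^1$ open set in
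which the continuations of the saddles belong to transitive hyperbolic
sets that form a cycle. This gives item 2 on a $C^1$ open set. Choose in
it a smooth $f_0$ with hyperbolic fixed points, a short arc in
$W^u(P)\pitchfork W^s(Q)$, and small balls around the fixed points.
Items 1 and 3 hold near $f_0$ by the stable manifold theorem.

The first two conditions of preparedness hold densely by Sternberg's
linearization theorem \cite{Ste58}. It remains to obtain the third.

Suppose $r\ge2$. Use $C^2$ coordinates on $W^u_{\rm loc}(P)$, depending
continuously on $g$, in which $Dg(P)$ is multiplication by $\alpha$.
Since $g^{-1}(z)=\alpha^{-1}z+O(|z|^2)$, with the corresponding bound on
the derivative, the maps $\alpha^ng^{-n}$ converge in $C^1$, uniformly
for $g$ near $f_0$. The limit is a linearization that depends
continuously on $g$ in $C^1$, and any other $C^1$ linearization differs
from it by a linear map. So the third condition is automatic if the arc
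is short enough and $\cU$ is small enough.

Suppose $r=1$, and let $g$ satisfy the first two conditions. Take a
backward iterate $\gamma^-\subset\{y=0\}$. Choose a flow $X^\tau$ of
$\mathbb C$, supported in a thin neighborhood $\Delta$ of $\gamma^-$,
such that $X^1$ sends a very short subarc of $\gamma^-$ onto $\gamma^-$.
The sets $\alpha^{-j}\Delta$ are pairwise disjoint. Let $\beta$ be a
bump function with small support, equal to $1$ near $0$. Compose $g$
with the maps
$$(z,y)\longmapsto
\bigl(\alpha^{-j}X^{\beta(|\alpha|^jy)/n}(\alpha^jz),\,y\bigr),
\qquad 1\le j\le n.$$
They have disjoint supports. Since multiplication by $\alpha$ is
conformal, they are $O(1/n)$-close to the identity in $C^1$, uniformly
in $j$. The new map has the same arc $\gamma_g$, and its far backward
iterates are similar copies of the very short subarc. So the new map is
prepared, with a smaller $N_P$.
\end{proof}

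We fix $\cU$ from now on, and always take $N_P\subset\inte V_P$ and
$N_Q\subset\inte V_Q$.

\begin{Lemma}\label{Lem:tangency}
Let $h\in\cU$ be prepared, $\gamma=\gamma_h$ and $\eta>0$. Every
neighborhood of $h$ contains a smooth $g$, equal to $h$ on $N_Q$ and on
the forward orbit of $J=\gamma([-5,5])$, such that
$J\subset W^u(Q)\cap W^s(Q)$ and
\begin{equation}\label{eq:tame}
d\bigl(g^i\gamma(x),g^i\gamma(x')\bigr)\le L|x-x'|+\eta
\qquad(i\in\mathbb Z,\ x,x'\in[-5,5]).
\end{equation}
\end{Lemma}

\begin{proof}
It suffices to make finitely many perturbations, each arbitrarily
$C^\ell$ small, for a given finite $\ell\ge1$. We keep the name $g$ for
the current map.

All supports are chosen outside $N_P\cup N_Q$. A perturbation described
in a chart, near a point of a homoclinic or heteroclinic orbit, is
transported by a fixed iterate to a point of that orbit outside
$N_P\cup N_Q$. The auxiliary tangencies are created at distinct points
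of $\gamma((5,6))$. The supports are small enough to avoid the other
orbits in use, including those of the parts of $\gamma$ needed later.

\smallskip\noindent\emph{Step 1: a connection from $Q$ to $P$.}
Take $w\in W^u(\Lambda_Q)\cap W^s(\Lambda_P)$ outside $N_P\cup N_Q$. It
is isolated in the closure of its orbit. It lies neither on the orbit of
$\gamma$ nor on a homoclinic orbit of $Q$. By transitivity of the two
hyperbolic sets, there are $w^-\in W^u(Q)$ and $w^+\in W^s(P)$
arbitrarily close to $w$, such that the past of $w^-$ and the future of
$w^+$ avoid a fixed ball around $w$. A small translation in this ball
connects them.

Now a fixed iterate sends a neighborhood of a point $e=(u_e,0,0)\in N_Q$
to a neighborhood of a point $(0,y_e)\in N_P$. After another small
perturbation, the derivative at $e$ of its $z$-component restricts to an
isomorphism $\Theta$ from the $(u,c)$-plane to $\mathbb C$. We repeat
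this step before each of Steps 3--5.

\smallskip\noindent\emph{Step 2: passing near $P$.}
Put $\delta=|\alpha|^{-m}$, and let $m\to\infty$ along a sequence with
$e^{im\theta}\to R$. Any rotation $R$ can be obtained. Suppose that
perturbations tending to zero make $W^u(Q)$ contain arcs
\begin{equation}\label{eq:shape}
\tau\longmapsto e+\delta\,(\Gamma(\tau),0)+o(\delta).
\end{equation}
Here $\Gamma$ is a compact arc in the $(u,c)$-plane with
$R\Theta\Gamma$ inside the chart at $P$, and the error estimate holds
for all derivatives. After the connection and $m$ iterates in $N_P$,
these arcs converge smoothly to $(R\Theta\Gamma,0)$.

If this limit has contact of order $k$ with $\gamma^-$ at a point, then
a further perturbation, tending to zero and supported near the
corresponding point of $\gamma$, gives contact of order at least $k$
between $W^u(Q)$ and $\gamma\subset W^s(Q)$. If the limit is the
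backward iterate of $J$, then such a perturbation near $J$ puts the arc
exactly on $J$.

\smallskip\noindent\emph{Step 3: a first tangency.}
The $u$-axis, translated by $\delta\tau_0$ in the $c$-direction, gives
\eqref{eq:shape} with $\Gamma(\tau)=(\tau,\tau_0)$. The line
$R\Theta\Gamma$ is arbitrary. Choosing it tangent to $\gamma^-$, we
obtain a homoclinic tangency of $Q$.

\smallskip\noindent\emph{Step 4: raising the order.}
Suppose that there is a tangency of order at least $k\ge1$. After a
small perturbation, $W^u(Q)$ enters $N_Q$ as a curve
$$t\longmapsto(\varphi(t),c_0+t,s(t)),\qquad
\varphi(t)=bt^{k+1}+O(t^{k+2}),\quad b\ne0.$$
Choose $R$ so that, near a new point, $\gamma^-$ is the image under
$R\Theta$ of a graph $\tau\mapsto(G(\tau),\tau)$. Write the Taylor
polynomial of $G$ of degree $k+1$ at that point as $\sum_jG_j\tau^j$,
and assume first that $G_{k+1}\ne0$.

By rational independence and Kronecker's theorem, we can let
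$m,n\to\infty$ so that
$$e^{im\theta}\to R,\qquad
\kappa:=\lambda^n\mu^{-(k+1)n}\delta^k\to G_{k+1}/b.$$
The sign of $\kappa$ is set by the parity of $n$, since $\lambda<0$. Put
$\varepsilon=\delta\mu^{-n}$. Then
$\varepsilon^k=\kappa(\mu/\lambda)^n\to0$. Near the entry point, add to
the $u$-coordinate the polynomial
$$p(t)=\lambda^{-n}\Bigl(u_e+\delta\sum_{j=0}^kG_j(t/\varepsilon)^j\Bigr),
\qquad t=c-c_0.$$
Its coefficients tend to zero, because
$\lambda^{-n}\delta\varepsilon^{-j}=\varepsilon^{k+1-j}/\kappa$.

Put $t=\varepsilon\tau$ and iterate $n$ times in $N_Q$. The three
coordinates of the curve become
$$u_e+\delta\sum_{j=0}^{k+1}G_j\tau^j+o(\delta),\qquad
\mu^nc_0+\delta\tau,\qquad B^ns(0)+o(\delta).$$
For the last one we used $\|B\|^n\varepsilon=o(\delta)$. A translation
near $e$, which tends to zero, removes $\mu^nc_0$ and $B^ns(0)$. We
obtain \eqref{eq:shape} with $\Gamma$ the graph of the Taylor
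polynomial. If $G_{k+1}=0$, replace it by nonzero numbers tending to
zero and take a diagonal sequence. By Step 2, we get a tangency of order
at least $k+1$.

\smallskip\noindent\emph{Step 5: the long arc.}
Repeat Step 4 until the order is at least $\ell$, and write the entering
curve as before, with $\varphi(t)=O(t^{\ell+1})$. Cutting off $\varphi$
in a ball of radius $O(t_0)$ is a perturbation of $C^\ell$ size
$O(t_0)$. So we may assume that $\varphi=0$ for $|t|\le t_0$.

Since $\gamma^-$ omits a tangent direction, we can choose $R$ so that
the whole backward iterate of $J$ is $R\Theta\Gamma$, where
$\Gamma(\tau)=(G(\tau),\tau)$. Fix a small $\varepsilon_0>0$. Let
$e^{im\theta}\to R$, and choose $n$ so that
$\varepsilon=\delta\mu^{-n}\in[\mu\varepsilon_0,\varepsilon_0]$. Use
$$p(t)=\lambda^{-n}\bigl(u_e+\delta G(t/\varepsilon)\bigr),$$
with $G$ extended smoothly. This tends to zero with all derivatives. The
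computation of Step 4 again gives \eqref{eq:shape}, and Step 2 gives
$J\subset W^u(Q)$.

Finally we check \eqref{eq:tame}. The forward iterates of $J$ are those
for $h$. For fixed $j$, its $j$-th backward iterate converges to the one
for $h$. The earlier iterates in the last passage through $N_P$ have
diameter $O(|\alpha|^{-j})+o(1)$. All iterates before that passage have
diameter $O(\varepsilon_0)+o(1)$. Choose $j$ large, $\varepsilon_0$
small, and then $m$ large.
\end{proof}

To recognize our sinks under a conjugacy, we need two more terms. From
here on $\pi$ denotes a period. Let $\pi>2T$ be integers. An orbit of
period $\pi$ is \emph{$(\pi,T)$-simple} if $\pi-T$ consecutive points of
it lie in one ball $V_O$. The maximal run containing these points is its
\emph{stay}. Any run of more than $T$ points in one ball is part of the
stay. A point $x$ of the orbit is a \emph{base point} if the stay is in
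$V_Q$ and begins between $1$ and $i_0$ iterates after $x$.

\begin{Lemma}\label{Lem:curve}
Let $h\in\cU$ be prepared, $\eta>0$ and $N\in\mathbb N$. Every
neighborhood of $h$ contains a smooth $g$ with the following property.
There are integers $T$ and $\pi>2T+N$, a smooth embedded arc
$\sigma:[-5,5]\to M$ that is $\eta$-close to $\gamma_h$, and an open
neighborhood $W$ of $\sigma$, such that
\begin{enumerate}
\item $g^\pi\circ\sigma=\sigma$, the arcs $g^i(\sigma)$ with
$0\le i<\pi$ are disjoint, and $Dg^\pi$ has norm less than $1/4$ on
$T_\sigma M/T\sigma$;
\item inequality \eqref{eq:tame} holds with $\sigma$ in place of $\gamma$;
\item $\overline W\cap V_Q=\emptyset$,
$g^i(\overline W)\subset\inte V_Q$ for $i_0\le i\le i_0+T$, and
$g^i(\sigma)\subset\inte V_Q$ for $i_0\le i\le i_0+\pi-T+N$;
\item every $(\pi,T)$-simple orbit is a saddle, or meets $\sigma$, or
meets $W$ at distance less than $\eta$ from an endpoint of $\sigma$.
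\end{enumerate}
\end{Lemma}

\begin{proof}
Start with $g$ and $J$ from Lemma \ref{Lem:tangency}, applied with
$\eta/2$. Write $w=(c,s)$ and $B_1=\mu\oplus B$. Choose $k$ and
$k'\ge i_0$ so large that
$$g^{-k}\gamma(x)=(u(x),0),\qquad g^{k'}\gamma(x)=(0,w(x))$$
lie in $\inte N_Q$, as do all earlier, respectively later, iterates. Put
$T=k+k'+N$.

By item 1 of Lemma \ref{Lem:open}, there is $C$ such that, for maps near
$g$, an orbit segment in $V_Q$ lies in $N_Q$ except for its first and
last $C$ points. Choose a small neighborhood $W$ of $J$ that satisfies
the conditions in item 3, and for which $g^i(\overline W)\subset\inte N_Q$
when $0\le i-k'\le T+C$ or $0\le-i-k\le T+C$.

Consider the homoclinic orbits of fixed points $O$ that avoid $W$ and
have at most $T$ points between their two tails in $V_O$. Up to time
shift they form a compact family, disjoint from the orbit of $J$. As in
the proof of the Kupka--Smale theorem, a small perturbation supported
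away from that orbit and from $N_Q$ makes them all transverse. We assume
that this has been done.

The two arcs
$$x\mapsto g^k\bigl(u(x),B_1^nw(x)\bigr),\qquad
\sigma_n(x)=g^{-k'}\bigl(\lambda^{-n}u(x),w(x)\bigr)$$
converge smoothly to $\gamma|_{[-5,5]}$. Choose smooth diffeomorphisms
$\phi_n\to{\rm id}$, supported in a neighborhood of $J$ that avoids its
other iterates, which send the first arc to the second pointwise. For
$g_n=\phi_n\circ g$, each point of $\sigma_n$ has period $\pi=n+k+k'$,
and the iterates of $\sigma_n$ are disjoint. Each iterate is uniformly
close to an iterate of $J$ or to $Q$. So items 2 and 3 hold for large
$n$. Along $\sigma_n$,
$$\|\wedge^2Dg_n^\pi\|\le{\rm const}\cdot(|\lambda|\mu)^n\longrightarrow0.$$
The tangent vector of $\sigma_n$ is fixed, so the same bound holds on
the normal quotient. This proves item 1.

For item 4, consider first $(\pi,T)$-simple orbits of $g_n$ that avoid
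$W$. As $n\to\infty$, any Hausdorff limit of such orbits is the closure
of one of the transverse homoclinic orbits above, hence a hyperbolic
set. So for large $n$ all these orbits are saddles.

Next let a $(\pi,T)$-simple orbit pass through $p\in W$. Its stay
contains the two runs that begin at time $k'$ and end at time $\pi-k$,
and it does not contain time $0$. By the choice of $C$ and $W$, the
orbit is therefore in $N_Q$ from time $k'$ to time $\pi-k$. Hence
$(u,w)=g_n^{-k}(p)$ satisfies
$$w=B_1^n\,{\rm pr}_w\,g_n^{k+k'}(u,w).$$
For large $n$ the right side is a contraction in $w$, so $u$ determines
$w$. If $u\in u([-5,5])$, it follows that $p\in\sigma_n$. Otherwise $p$
is close to an endpoint, because $W$ is small. We take $g_n$ and
$\sigma_n$ with $n$ large.
\end{proof}

The next lemma turns the periodic curve into an open property.

\begin{Lemma}\label{Lem:sink}
Let $\cV\subset\cU$ be open and nonempty, $\eta>0$ and $N\in\mathbb N$.
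Let $E\subset[-1,1]$ be a finite set containing $0$. There are a
nonempty open set $\cV'\subset\cV$, integers $T$ and $\pi>2T+N$, a
closed topological ball $D$, and smooth diffeomorphisms $\phi_a$
$(a\in E)$ supported in $\inte D$, with $\phi_0={\rm id}$, such that the
following hold. For $f\in\cV'$ and $a,b\in E$, put $f_a=f\circ\phi_a$.
Then $f_a\in\cV$, and
\begin{enumerate}
\item the sets $f^i(D)$, $0\le i<\pi$, are disjoint,
$f^\pi(D)\subset\inte D$, and $f_a^\pi$ has a sink $p_a$ that attracts
$D$;
\item $d(p_a,\gamma_f(a))<\eta$, $p_a$ is a base point, and
$f_a^i(p_a)\in V_Q$ for $i_0\le i\le i_0+\pi-T+N$;
\item every $(\pi,T)$-simple orbit of $f_a$ is a saddle, or is the orbit
of $p_a$, or has a base point $\eta$-close to $\gamma_f(5)$ or
$\gamma_f(-5)$;
\item $f_a$ and $f_b$ are conjugate by a homeomorphism supported in
$K=\bigcup_{i=0}^{\pi-1}f^i(D)$ that moves points by at most
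$2L|a-b|+\eta$.
\end{enumerate}
If finitely many trapping regions of this kind, with periods at most
$N$, are already given for all maps in $\cV$, then $K$ can be chosen
disjoint from them.
\end{Lemma}

\begin{proof}
Fix $0<\eta'\ll\min(\eta,1)/L$, and shrink $\cV$ so that $\gamma_f$
varies by less than $\eta'$. Apply Lemma \ref{Lem:curve} with $\eta'$ to
a prepared map in $\cV$. The curve $\sigma$ consists of normally
attracting fixed points of $g^\pi$. Near its interior,
$\lim_jg^{j\pi}$ is a smooth retraction onto it (see \cite{HPS77}). So
there are smooth coordinates $(x,v)$ with $\sigma(x)=(x,0)$ and
$$g^\pi(x,v)=(x,\Psi(x,v)),\qquad \Psi(x,0)=0,\qquad
\|\partial_v\Psi\|\le1/4.$$

Put $D=\{|x|\le5-\eta',\ |v|\le\rho\}$. Take $\rho$ so small that
$D\subset W$, that the first $\pi$ iterates of $D$ are disjoint, and
that $g^i(x,v)$ is $\eta'$-close to $g^i\sigma(x)$ for $0\le i\le\pi$.
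The points of $\sigma$ are periodic of period greater than $N$, so they
lie outside the previously given trapping regions. For small $\rho$, the
iterates of $D$ avoid those regions too.

Let $\varepsilon>0$ be small. Precompose $g$ with a diffeomorphism,
supported near $D$, that equals $(x,v)\mapsto((1-\varepsilon)x,v)$ on
$D$. Call the result $\tilde g$. Define
$$\phi_a(x,v)=\bigl(x+\varepsilon a\chi(x)\beta(v),\,v\bigr).$$
Here $\chi$ and $\beta$ are bump functions. The first equals $1$ on
$[-1,1]$, is supported in $(-4,4)$, and has $|\chi'|\le1/2$. The second
equals $1$ for $|v|\le\rho/2$ and is supported in $|v|<\rho$. All maps
$\tilde g\circ\phi_a$ tend to $g$ as $\varepsilon\to0$. After fixing
$\varepsilon$, we take for $\cV'$ a sufficiently small neighborhood of
$\tilde g$.

The return map of $\tilde g\circ\phi_a$ sends $D$ into
$\inte D\cap\{|v|\le\rho/4\}$. On $D\cap\{|v|\le\rho/2\}$, its first
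coordinate is
\begin{equation}\label{eq:drift}
x\longmapsto(1-\varepsilon)\bigl(x+\varepsilon a\chi(x)\bigr).
\end{equation}
This has derivative in $(0,1-\varepsilon/2]$ and fixed point
$(1-\varepsilon)a$. So the return map has a triangular derivative there,
and is a contraction for a suitably weighted norm. These properties
persist in $\cV'$. Together with item 3 of Lemma \ref{Lem:curve}, they
give items 1 and 2.

For maps tending to $g$, any limit of $(\pi,T)$-simple orbits is a
$(\pi,T)$-simple orbit of $g$. Apply item 4 of Lemma \ref{Lem:curve} to
the limit. If it is a saddle, so are the nearby orbits. Otherwise the
nearby orbits meet $\inte D$, or meet $W$ near an endpoint of $\sigma$.
By item 3 of that lemma, their points in $W$ are base points. This
proves item 3 for small $\varepsilon$ and $\cV'$.

It remains to construct the conjugacy. Write $F_a=f_a^\pi|_D$. The maps
$F_a$ and $F_b$ agree near $\partial D$ and have the same image $D_1$.
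Define
$$H\bigl(F_a^j(q)\bigr)=F_b^j(q)\quad(q\in D\setminus D_1,\ j\ge0),
\qquad H(p_a)=p_b.$$
These definitions fit together continuously along the sets
$F_a^j(\partial D)$, because $F_a=F_b$ near $\partial D$. Continuity at
$p_a$ follows because $F_a^j(D)$ and $F_b^j(D)$ shrink to the respective
sinks. Thus $H$ is a homeomorphism of $D$, equal to the identity on
$D\setminus D_1$. Extend it by $f_b^iHf_a^{-i}$ on $f^i(D)$ for
$0<i<\pi$, and by the identity elsewhere. An orbit that enters $K$ does
so in $D\setminus D_1$. Hence $Hf_a=f_bH$ on $M$.

Let $\Delta_j$ be the difference of the $x$-coordinates of $F_a^j(q)$
and $F_b^j(q)$. Then $\Delta_0=0$. By \eqref{eq:drift}, if $\cV'$ is
small,
$$|\Delta_{j+1}|\le(1-\varepsilon/2)|\Delta_j|
+\varepsilon|a-b|+\varepsilon\eta'.$$
(The inequality also holds for $j=0$, since the two initial points
coincide.) Therefore $|\Delta_j|\le2|a-b|+2\eta'$. Item 2 of Lemma
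\ref{Lem:curve} and the choice of $\rho$ now give item 4.
\end{proof}

\begin{Remark}
The length of the curves is essential. If the diameters of all iterates
of the trapping balls tended to zero, the conjugacies of item 4 could
always be combined. All the maps $f_t$ constructed below would then be
conjugate.
\end{Remark}

\begin{proof}[\bf Proof of Proposition \ref{Prop:family}]
Choose open dense sets $\mathcal G_k$ with
$\bigcap_k\mathcal G_k\subset\cR$, and a complete metric on
$\Diff^r(M)$. Put $\cV_0=\cU$, $\pi_0=0$ and
$E_k=\{j/k:\ j\in\mathbb Z,\ |j|\le k\}$. Inductively apply Lemma
\ref{Lem:sink} to $\cV_{k-1}$ with
$$\eta=1/k,\qquad N=\max(k,\pi_{k-1}),\qquad E=E_k.$$
We obtain $\cV_k$, $\pi_k$, $T_k$, $D_k$ and $\phi_{k,a}$, and we keep
the trapping regions disjoint.

For a word $w=(a_1,\dots,a_k)\in E_1\times\dots\times E_k$, let
$\Phi_w=\phi_{1,a_1}\circ\dots\circ\phi_{k,a_k}$. The factors commute,
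and right composition with $\Phi_w$ is a homeomorphism of $\Diff^r(M)$.
There are finitely many words of length $k$. So, before going to the
next stage, we can shrink $\cV_k$ until each set $\cV_k\circ\Phi_w$ lies
in $\mathcal G_k$, has diameter less than $1/k$, and has closure
contained in $\cV_{k-1}\circ\Phi_{(a_1,\dots,a_{k-1})}$.

Every sequence $\mathbf a\in\prod_kE_k$ then determines a map
$f_{\mathbf a}\in\cR\cap\cU$, which depends continuously on $\mathbf a$.
Let $f$ be the map determined by the zero sequence. Then $f\in\cV_k$ for
all $k$, and
$$f_{\mathbf a}=\lim_{k\to\infty}f\circ\Phi_{(a_1,\dots,a_k)}.$$
On the trapping region $K_k=\bigcup_{i<\pi_k}f^i(D_k)$ we have
$f_{\mathbf a}=f\circ\phi_{k,a_k}$. Outside all these regions,
$f_{\mathbf a}$ and $f$ agree, together with their derivatives. The
orbit of $\gamma=\gamma_f$ avoids every $K_k$, because it lies in
$W^s(Q)$. So all the maps $f_{\mathbf a}$ agree with $f$ on that orbit.

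Fix a sequence $(q_k)$ that accumulates at every point of $[-1,1]$.
Given $t\in[-1,1]^{\mathbb N}$, let $a_{2k}$ be the point of $E_{2k}$
nearest to $t_k$, and let $a_{2k-1}$ be the point of $E_{2k-1}$ nearest
to $q_k$. Break ties to the left, and put $f_t=f_{\mathbf a}$. This is a
Borel map. Let $\mathbf b$ correspond in the same way to $t'$. We must
show that $f_{\mathbf a}\simeq f_{\mathbf b}$ if and only if
$a_k-b_k\to0$.

Suppose $a_k-b_k\to0$. Item 4 of Lemma \ref{Lem:sink} gives conjugacies
$H_k$, supported in the disjoint sets $K_k$, that converge uniformly to
the identity. Their infinite product is a continuous bijection, hence a
homeomorphism. It conjugates $f_{\mathbf a}$ to $f_{\mathbf b}$.

Conversely, suppose $Hf_{\mathbf a}=f_{\mathbf b}H$. Let $p_k\in D_k$ be
the sink of $f_{\mathbf a}$ of period $\pi_k$, and $p'_k\in D_k$ that of
$f_{\mathbf b}$. By item 1 of Lemma \ref{Lem:open}, there is a constant
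$C$ with the following property. After its first and last $C$ points are
removed, an orbit segment in $V_Q$ is sent by $H$ into $V_{H(Q)}$. The
same holds for $H^{-1}$, with the two balls exchanged.

For $k\ge2C$, item 2 of Lemma \ref{Lem:sink} shows that the orbit of
$H(p_k)$ is $(\pi_k,T_k)$-simple, with its stay in $V_{H(Q)}$. It avoids
the regions $K_l$ with $l\ne k$, since their periodic points have other
periods. It is topologically attracting, so it is not a saddle. By item
3 of that lemma, it has a base point $x_k$ that either equals $p'_k$ or
is $1/k$-close to $\gamma(\pm5)$. In particular $H(Q)=Q$.

By the choice of $C$, the map $H$ matches the beginnings of the two
stays up to $C$ iterates. Both $p_k$ and $x_k$ are base points, so
$$H(p_k)=f_{\mathbf b}^{j_k}(x_k),\qquad |j_k|\le C+i_0.$$
Suppose that $a_k\to a$ and $b_k\to b$ along a subsequence. Passing to a
further subsequence, we obtain
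\begin{equation}\label{eq:limit}
H(\gamma(a))=f^j(\gamma(x))
\quad\text{for some } |j|\le C+i_0\text{ and }x\in\{b,5,-5\}.
\end{equation}

Apply this first to odd indices, for which $a_k=b_k$ and every
$a\in[-1,1]$ is a limit. Since $H\circ\gamma$ is injective, the
alternative $x=\pm5$ occurs for only finitely many $a$. For all other
$a$ we get
$$H(\gamma(a))\in\{f^j(\gamma(a)):\ |j|\le C+i_0\}.$$
By continuity, this holds for every $a\in[-1,1]$. The arc $\gamma$ is
disjoint from its iterates, so distinct points of it have distinct
orbits. Hence $x=a$ in \eqref{eq:limit}, for any subsequence. As
$a\ne\pm5$, it follows that $b=a$. Thus $a_k-b_k\to0$.
\end{proof}

\end{document}
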